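\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Decidability of the Elementary Theory of a Relatively Hyperbolic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated relatively hyperbolic group, possibly with torsion. We prove that every first-order sentence about $G$ can be algorithmically translated into a boolean combination of sentences about the peripheral subgroups. Hence the elementary theory of $G$ is decidable whenever the theories of these subgroups are. This applies to all toral relatively hyperbolic groups, and in particular to limit groups.
\end{abstract}

\section{Introduction}

Kharlampovich and Myasnikov proved in \cite{KM} that torsion-free hyperbolic groups have decidable elementary theories. Toral relatively hyperbolic groups occur throughout their proof, but the theories of these groups are not decided there. We will prove the following result. Unless a formula is called coefficient-free, it may contain the generators of the group as constants.

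\begin{theorem}\label{main}
Let $G$ be a finitely generated group that is hyperbolic relative to subgroups $P_1,\ldots,P_m$. There is an algorithm that transforms a first-order sentence about $G$ into an equivalent boolean combination of sentences, each about one of the groups $P_i$. The same holds for formulas whose free variables range over the subgroups $P_i$. In particular, if all the $P_i$ have decidable elementary theories, then so does $G$.
\end{theorem}

Torsion is allowed, and the reduction needs no assumption on the $P_i$. Theorem \ref{main} will be proved in Section \ref{sec:alg}. It implies

\begin{theorem}\label{poly}
A finitely generated group that is hyperbolic relative to virtually polycyclic subgroups has decidable elementary theory if and only if these subgroups are virtually abelian.
\end{theorem}

Thus the theory is decidable for every hyperbolic group, every toral relatively hyperbolic group and, by \cite{D03}, every limit group. By \cite{Farb}, a lattice in the isometry group of a rank one symmetric space of non-compact type has decidable theory exactly when it is uniform or the space is real hyperbolic.

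The main step is a bound on quantifiers. Let $G$ be a group with a generating set, possibly infinite. Denote the word length by $|g|$ and the word metric by $d$.

\begin{definition}
The metric $d$ is \emph{admissible} if the Cayley graph is hyperbolic, the action of $G$ on it is acylindrical, and there are a constant $K$ and a finite set $\Phi\subset G$ with the following property.

{\rm (T)} If an element $g$ of finite order moves vertices $x,y$ by at most $\varepsilon$, then $u^{-1}gu\in\Phi$ for every vertex $u$ of a geodesic $[x,y]$ at distance at least $\varepsilon+K$ from both ends.
\end{definition}

For torsion-free groups, (T) holds with $\Phi=\{1\}$.

\begin{theorem}\label{bound}
Let $G$ have an admissible metric. There is an algorithm that computes, from a coefficient-free formula $\phi(x_1,\ldots,x_k,y)$, a number $N$ such that $G$ satisfies
\begin{equation}\label{wit}
\forall x_1\ldots\forall x_k\,\Big(\exists y\,\phi\ \rightarrow\ \exists y\,\big(\phi\wedge |y|\le N(1+|x_1|+\dots+|x_k|)\big)\Big).
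\end{equation}
\end{theorem}

The existential theory of a free group was decided by Makanin \cite{Mak}, and its elementary theory in \cite{KMel}. Dahmani \cite{D09} proved the existential analogue of the last assertion of Theorem \ref{main} for torsion-free groups. Dahmani and Guirardel \cite{DG} decided the existential theory of hyperbolic groups with torsion. Sela eliminated quantifiers over torsion-free hyperbolic groups \cite{S7} and obtained a non-effective reduction of sentences over a free product to sentences over its factors \cite{S10}. For finite generating sets, the existence of the bounds (\ref{wit}) is called elementary boundedness by Debruille \cite{Deb}, who proved it for positive formulas over torsion-free hyperbolic groups. The subgroups $V$ and $W$ used below, and their connection with (\ref{wit}), appear for ultrapowers in \cite{Deb}, where the subgroups are attributed to Ould Houcine.

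Our proof does not use the solution of Tarski's problems. It applies the shortening argument of Rips and Sela \cite{RS} to a witness of an arbitrary formula. If (\ref{wit}) cannot be derived from a certain recursive set of axioms, then in some model of the axioms a shortest witness is much longer than the parameters. We rescale to get an $\R$-tree and show that a witness can be found in a subgroup $U$ of a very special form, in which the formula keeps its meaning (Section \ref{sec:app}). An automorphism of $U$ then produces a witness shorter than the shortest one (Section \ref{sec:short}). The resulting algorithm depends on finitely many constants of $G$, and we do not estimate its complexity.

\section{Preliminary facts}

\subsection{Relatively hyperbolic groups}

\begin{lemma}\label{adm}
Let $G$ be as in Theorem \ref{main} and let $S$ be a finite generating set. The word metric of $S\cup P_1\cup\dots\cup P_m$ is admissible.
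\end{lemma}

\begin{proof}
For hyperbolicity and acylindricity see \cite{O06} and \cite[Proposition 5.2]{O16}. Let $Z\supset G$ be the cusped space, a proper hyperbolic space on which $G$ acts properly. We use the standard comparison of the two kinds of geodesics between elements of $G$ (see \cite[Sections 7, 8]{Hr}). The vertices of a relative geodesic are uniformly close in $Z$ to the $Z$-geodesic. An element of $G$ that is close to the $Z$-geodesic is at bounded $d$-distance from the relative geodesic.

Let $g,x,y,u$ be as in (T), and take Gromov products in $Z$. Since $u$ is close to $[x,y]_Z$, one of $(x|gu)_u$, $(y|gu)_u$ is uniformly bounded, say the first. Since $g$ has finite order, $(gu|g^{-1}u)_u\ge d_Z(u,gu)/2-O(1)$. So if $d_Z(u,gu)$ is large, then $(gx|u)_{gu}=(x|g^{-1}u)_u$ is bounded too, and $u$ is close to $[x,gx]_Z$. This gives $d(u,x)\le\varepsilon+O(1)$, which is impossible for large $K$. Hence $d_Z(u,gu)$ is bounded, and $u^{-1}gu$ lies in a fixed finite set.
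\end{proof}

Until Section \ref{sec:red}, $G$ is any group with an admissible metric. We assume $1\in\Phi$.

\subsection{A recursive theory}

\begin{lemma}\label{facts}
For a sufficiently large integer $K$ and a suitable multiple $n$ of $K!$, the following hold.
\begin{enumerate}
\item[(1)] If $h$ is loxodromic, then $d(x,h^ix)\ge |i|/K$ for all $x,i$. Otherwise $d(x,h^2x)\le d(x,hx)+K$ for all $x$.
\item[(2)] For loxodromic $h$, the set $E(h)=\{g: gh^ng^{-1}=h^{\pm n}\}$ is a self-normalizing subgroup, equal to $E(h')$ for each of its loxodromic elements $h'$. It has a normal subgroup $\langle c\rangle$, with $c$ loxodromic, that contains all its $n$-th powers.
\item[(3)] For loxodromic $c$ and $i,j>0$ we have $d(x,cx)\le Kd(x,c^ix)$ and
\[ d(x,c^{i+j}x)\ge d(x,c^ix)+d(x,c^jx)-Kd(x,cx).\]
\item[(4)] Let $\varepsilon\ge1$ and $d(x,y)\ge K\varepsilon$, and consider the set of elements moving $x$ and $y$ by at most $\varepsilon$. If it contains a loxodromic element $h$, it lies in $E(h)$. Otherwise it has at most $K$ elements.
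\end{enumerate}
\end{lemma}

\begin{proof}
These are standard consequences of acylindricity. Every element is elliptic or has stable translation length $\tau$ bounded below by a fixed positive constant \cite[Lemma 2.2]{Bow}. This gives (1). A loxodromic element lies in a unique maximal virtually cyclic subgroup \cite[Lemma 6.5]{DGO}. The maximal finite normal subgroup of that group almost fixes the axis, so it has bounded order. This gives (2).

If $r$ is the distance from $x$ to a quasi-axis of $c$, then $i\tau\le d(x,c^ix)\le i\tau+2r+O(1)$. The lower bound on $\tau$ gives $r=O(d(x,c^ix))$, and (3) follows.

The elements in (4) act on the middle part of $[x,y]$ as translations, up to a uniformly bounded error. The elliptic ones therefore almost fix a long segment, and their number is bounded. The same applies to the commutators $[g,h^i]$ for $i$ in a fixed range. Two of these commutators coincide, so $g$ commutes with a non-trivial power of $h$.
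\end{proof}

We also fix finitely many elements of $G$. Whenever two tuples of distinct elements of $\Phi$ are conjugate, we fix a conjugator. For each subgroup $C\subset\Phi$, with centralizer $H$, one of the following holds by \cite[Theorem 1.1]{O16} and \cite[Lemmas 5.5, 5.6]{Hull}. We fix the data that occur in it.
\begin{enumerate}
\item[(i)] $H$ lies in a ball of some radius.
\item[(ii)] $H\subset E(a)$ for a loxodromic element $a\in H$.
\item[(iii)] $H$ normalizes a finite subgroup $C'\supset C$ and contains a loxodromic element $a$ with $E(a)=\langle a\rangle\times C'$. It also contains an element $b$ such that the sets $E(a)b^{\pm i}E(a)$, $i\ge0$, are pairwise disjoint.
\end{enumerate}
For $b$ one takes a high power of a loxodromic element independent of $a$. Then the distances $d(E(a),b^iE(a))$, $i\ge0$, are distinct.

Consider the two-sorted structure formed by the group $G$, the ordered ring $\mathbb Z$, the maps $g\mapsto|g|$ and $(g,i)\mapsto g^i$, and constants for $\Phi$ and the elements just fixed. Being loxodromic is definable by (1). Let $\mathcal T$ consist of the following sentences, all true in this structure:
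\begin{itemize}
\item the axioms of groups and of discretely ordered rings, the laws of exponents, and the least number principle for all formulas;
\item the statements that $d$ is a left-invariant metric, satisfies the four-point inequality with the constant of $G$, and has points at every intermediate distance between any two points;
\item the statement that conjugates and non-zero powers of loxodromic elements are loxodromic, Lemma \ref{facts}, and (T) for elements with $g^n=1$;
\item the stated properties of the fixed elements.
\end{itemize}
This is one recursive scheme together with finitely many sentences. So the consequences of $\mathcal T$ can be enumerated, even if $G$ has unsolvable word problem.

\subsection{The limit tree}\label{sec:tree}

Let $G^*$ be a $(2^{\aleph_0})^+$-saturated model of $\mathcal T$, and let $\ell$ be an infinite positive integer of this model. Exponents, the word ``loxodromic'' and the groups $E(h)$ now refer to $G^*$. Let $\|g\|$ be the standard part of $|g|/\ell$, and put
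\[ W=\{g\in G^*:\|g\|<\infty\},\qquad V=\{g\in G^*:\|g\|=0\}.\]
The space $T=W/V$, with distance $\|g^{-1}h\|$, is geodesic and $0$-hyperbolic, so it is an $\R$-tree. The group $W$ acts on it transitively, and $V$ is the stabilizer of the base point $o$. All the fixed elements lie in $V$.

Arcs are compact and non-degenerate. Two arcs \emph{overlap} if they share an arc. We denote by $\Fix(J)$ the pointwise stabilizer of an arc $J$ in $W$. A \emph{marking} of $J$ is a choice of elements $p_x\in W$, $x\in J$, with $p_xo=x$. We write $p_{xy}=p_x^{-1}p_y$.

Let $E=E(h)$, and suppose that the element $c$ of Lemma \ref{facts}(2) fixes a point $x=uV$ of $T$. By (1), (3) and the least number principle, the signed standard part of $d(u,c^iu)/\ell$ is a homomorphism from $\langle c\rangle\cap W$ onto $\R$. So the orbit of $x$ under this group is a line, on which the group acts by translations. Being an axis, this line does not depend on $x$ and is invariant under $E\cap W$. We call such lines, and the arcs contained in them, \emph{periodic}.

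An arc $w$ is \emph{isolated} if it does not lie in the axis of an element of $W$ with translation length in $(0,|w|/4K]$. In that case two distinct, equally oriented translates of $w$ in a common arc differ by a shift of more than $|w|/4K$. Hence each point of an arc lies in at most $M=8K+2$ oriented translates of $w$ contained in that arc.

\begin{lemma}\label{tree}
\begin{enumerate}
\item[(a)] Distinct periodic lines do not overlap. The stabilizer of the line $\Lambda$ defined by $E$ is $E\cap W$. There is a homomorphism $s:\R\to\langle c\rangle\cap W$ such that $s(t)$ translates $\Lambda$ by $t$. Each $g\in E\cap W$ satisfies $gs(t)g^{-1}=s(\pm t)$, with the sign independent of $t$.
\item[(b)] If $J$ is not periodic, then $|\Fix(J)|\le K$, and for some $\eta>0$ every element moving both ends of $J$ by at most $\eta$ fixes $J$.
\item[(c)] An arc without periodic subarcs has arbitrarily short isolated initial segments.
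\item[(d)] If $J$ is not periodic, it has a marking for which the map $g\mapsto p_x^{-1}gp_x$ on $\Fix(J)$ is independent of $x$ and has image $C\subset\Phi$. If the map for one given $p_x$ has image in $\Phi$, we can keep this $p_x$.
\end{enumerate}
\end{lemma}

We call a marking as in (d) a marking \emph{of type $C$}. Its elements $p_{xy}$ centralize $C$.

\begin{proof}
We refer to the items of Lemma \ref{facts}.

(a) If two periodic lines overlap, the corresponding elements $c$ fix a common arc. By (4) and (2) the two groups $E$ coincide, and so do the lines. The claim about the stabilizer follows because $E$ is self-normalizing. For each $t$ in a basis of $\R$ over $\mathbb Q$, saturation gives an exponent $i_t$, divisible by all standard positive integers, such that $c^{i_t}$ translates by $t$. Extend $t\mapsto i_t$ linearly and put $s(t)=c^{i_t}$.

(b) Suppose that loxodromic elements move the ends of $J$ by arbitrarily small amounts. By (4), those with small enough displacement lie in one group $E$. By (2) and (3), its element $c$ fixes both ends, so $J$ is periodic. Thus for small $\eta$ there are at most $K$ elements moving the ends by at most $\eta$. Decrease $\eta$ until all of them fix $J$.

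(c) Otherwise, for all large $j$, the initial segment of length $2^{-j}$ lies in the axis of an element $g_j$ with translation length in $(0,2^{-j}/4K]$. The $g_j$ are loxodromic by (1), and $E(g_j)=E(g_{j+1})$ by (4). As in (b), the element $c$ of this group fixes the initial point. Then the axis of $g_j$ is periodic, a contradiction.

(d) The elements of $\Fix(J)$ satisfy $g^n=1$. Apply (T) with $\varepsilon/\ell$ infinitesimal. It gives, for each $x\in J$, an element $p_x$ with $p_xo=x$ that conjugates $\Fix(J)$ into $\Phi$. The resulting embeddings into $\Phi$ are conjugate to each other. Multiplying the $p_x$ by fixed conjugators, which lie in $V$, makes them all equal.
\end{proof}

\section{Subgroups generated by arcs}

\subsection{Presentations}

Let $\mathcal S$ be a family of marked arcs or lines. The elements $p_{xy}$, where $x\ne y$ lie in one member of $\mathcal S$, are called \emph{pieces}. Let $B(\mathcal S)$ be the subgroup generated by $V$ and the pieces. An \emph{overlap relation} is an equality in $W$ of the form
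\begin{equation}\label{ov}
p_{xy}=v\,p_{zw}\,v',\qquad v,v'\in V,
\end{equation}
between two pieces. It says that $p_xvp_z^{-1}$ maps $[z,w]$ onto $[x,y]$.

\begin{lemma}\label{pres}
The group $B=B(\mathcal S)$ is presented over $V$ by the pieces, the relations $p_{xy}p_{yz}=p_{xz}$ (with $p_{xx}=1$), and the overlap relations. An element $g\notin V$ lies in $B$ if and only if $[o,go]$ is a finite union of translates of subarcs of members of $\mathcal S$. The orbit $Bo$ is a subtree, and $g\in B$ whenever $gBo$ meets $Bo$.
\end{lemma}

\begin{proof}
A word in pieces and elements of $V$ traces a path in $T$. Suppose that this path backtracks at the subword $p_{xy}vp_{zw}$. The maximal cancelling arc gives a relation $p_{yy'}=vp_{zz'}v'$, with $y'\in[x,y]$ and $z'\in[z,w]$. It transforms the subword into $p_{xy'}v'^{-1}p_{z'w}$. Either this junction no longer backtracks or a piece has disappeared. So the relations transform every word into one without backtracking. Such a word traces a geodesic, and represents an element of $V$ only if it contains no piece. All the assertions follow, using $V\subset B$.
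\end{proof}

\subsection{Minimal arcs}

Let $D$ be a disjoint union of finitely many arcs of $T$. A \emph{band} is an isometry between two subarcs of $D$ given by a specified element of $W$. A \emph{system} is a finite set of bands closed under inversion. A \emph{germ} is a point of $D$ together with a direction in $D$ at that point. A band acts on the germs of its domain, so a system partitions the germs into orbits.

\begin{definition}
An arc is \emph{minimal} if it carries a system for which the orbit of every germ is dense.
\end{definition}

A periodic arc is minimal, since it carries an irrational rotation. Part (b) of the next lemma is a form of Imanishi's theorem (see \cite{GLP}). We prove it in the form that we need.

\begin{lemma}\label{im}
\begin{enumerate}
\item[(a)] Suppose that all orbits of germs of a system on $D$ are dense. Then every arc $J\subset D$ is minimal, and $D$ is a finite union of translates of subarcs of $J$.
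\item[(b)] Given a system on an arc $I$ and a finite set $\Sigma\subset I$, there is a finite subdivision of $I$, using all points of $\Sigma$, into minimal arcs and arcs called \emph{edges}, with the following properties. A band whose domain overlaps an edge maps this whole edge onto an edge. A composition of bands that maps an edge to itself fixes it pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each germ has a representative segment that is carried into $J$ by a composition of bands. By compactness we can subdivide $D$ so that each part is carried into $J$ in this way. On $J$ itself we use the identity. Transporting the bands to $J$ by these maps gives a system whose orbits are the intersections of the old orbits with $J$.

(b) Add to $\Sigma$ the ends of $I$ and of the domains of the bands. Call an open interval \emph{free} if neither it nor any of its successive images meets $\Sigma$. The maximal free intervals are disjoint and are permuted isometrically, so their orbits are finite. Each orbit contains an interval with an end in $\Sigma$, since otherwise its intervals could be enlarged. So there are finitely many of them. We take their closed halves as edges.

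Let $D$ be the union of the remaining arcs, and let $\nu$ be a germ of $D$. Its orbit lies in $D$. The orbit is infinite, for otherwise a short interval representing $\nu$ would be free. Let $Q$ be the closure of the set of base points of this orbit, and consider the components of $\mathrm{int}(D)\setminus Q$. As long as the closure of a component misses $\Sigma$, bands map it onto components. No component is free, so each has the same length as one whose closure meets $\Sigma$. Thus there are finitely many components, and $Q$ is a finite union of arcs and points.

Let $Q(\nu)$ be the union of these arcs. It is non-empty, and its set of germs is invariant and contains $\nu$. If $\nu'$ is a germ of $Q(\nu)$, then $Q(\nu')\subset Q(\nu)$. The orbit of $\nu$ enters the interior of $Q(\nu')$, so the two sets are equal. Therefore the distinct sets $Q(\nu)$ have disjoint interiors, cover $D$, and have dense orbits of germs. Each meets $\Sigma$, so there are finitely many. Now apply (a).
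\end{proof}

\subsection{Generic arcs}

The following arcs play the role of Merzlyakov's words \cite{Mer}.

\begin{lemma}\label{gen}
There is a family $\mathcal G$ of at most $\aleph_1$ arcs of length $1$ with the following properties.
\begin{enumerate}
\item[(a)] If $\gamma,\gamma'\in\mathcal G$ and $g\gamma$ overlaps $\gamma'$, then $\gamma=\gamma'$ and $g\in\Fix(\gamma)$. In particular, no subarc of $\gamma$ is minimal.
\item[(b)] If some non-periodic arc has a marking of type $C$, then uncountably many members of $\mathcal G$ have one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be as in (b), and let $H$ be its centralizer in $W$. The orbit $Ho$ contains a non-periodic arc with pointwise stabilizer $C$. This excludes cases (i) and (ii) above. In case (iii) the group $C'$ fixes $Ho$ pointwise, so $C'=C$. Let $\Lambda$ be the periodic line of $E=E(a)=\langle a\rangle\times C$. Choose $s:\R\to\langle a\rangle$ as in Lemma \ref{tree}(a), and put
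\[ z_N=s(1/N)\,b\,s(1/N)\,b^2\cdots b^{N-1}s(1/N)\in H.\]

The corresponding path consists of $N$ periodic arcs, and consecutive arcs lie in different lines. So it is an arc $\gamma_N$ of length $1$. The pair of lines at the $i$-th junction is a translate of $\{\Lambda,b^i\Lambda\}$. By the choice of $b$, these pairs lie in different $W$-orbits. Suppose that $g$ maps a subarc of $\gamma_N$ of length at least $5/N$ into $\gamma_N$. Then $g$ fixes three consecutive junctions and preserves both lines at the middle one. So $g$ is conjugate by an element of $H$ into some $E\cap b^iEb^{-i}$, $i>0$. This intersection has no loxodromic element, so it equals $C$, and $g\in C$.

We construct the arcs $[o,zo]$ of $\mathcal G$ by transfinite induction, taking each $C$ uncountably often. Require that $z$ centralize $C$ and that $\|z\|=1$. For each rational $\varepsilon>0$, impose two first-order conditions on pairs of points of geodesics $[1,z]$ that are at least $\varepsilon\ell$ apart. No $g\notin C$ takes such a pair into the $\varepsilon\ell/10$-neighbourhood of $[1,z]$. No $g$ at all takes such a pair into the $\varepsilon\ell/10$-neighbourhood of $[1,z']$, where $z'$ is any earlier choice.

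The earlier arcs have no periodic subarcs. Hence every finite set of these conditions holds for $z_N$ with $N$ large, and $z$ exists by saturation. The new arc satisfies (a) and has pointwise stabilizer $C$. It has a marking of type $C$ by Lemma \ref{tree}(d).
\end{proof}

Let $U$ be the group $B(\mathcal S)$, where $\mathcal S$ consists of $\mathcal G$ and all minimal arcs. Let $\mathfrak A$ be the class of groups $B(\mathcal S')$, where $\mathcal S'$ is obtained from $\mathcal S$ by adding finitely many arcs. In particular, $U\in\mathfrak A$.

\section{Approximation of witnesses}\label{sec:app}

In this section formulas are coefficient-free and are written with $\neg,\wedge,\exists$. A formula is \emph{absolute} for a subgroup $A\le G^*$ if it has the same truth value in $A$ and in $G^*$ on all tuples from $A$.

\begin{prop}\label{app}
Suppose that $\psi(X,y)$ is absolute for all groups in $\mathfrak A$. Let $A\in\mathfrak A$, let $\bar a$ be a tuple from $A$, and suppose that $G^*\models\psi(\bar a,y_0)$ for some $y_0\in W$. Then $G^*\models\psi(\bar a,y)$ for some $y\in A$.
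\end{prop}

\begin{proof}
We may assume $y_0\notin V$. Write $A=B(\mathcal S')$ as above. Mark $I=[o,y_0o]$ by elements $p_x$, using $1$ and $y_0$ at the ends. We will describe the overlaps of $I$ by a set of first-order conditions, show that these conditions force $\psi$, and then satisfy any finite part of them in $A$.

\medskip\noindent{\bf Step 1: the conditions.}
Let $p$ be a piece of $I$ whose arc is not periodic. Let $q$ be a piece of $I$, of a member of $\mathcal G$, or of one of the finitely many added arcs. Consider solutions of
\begin{equation}\label{near}
p=uqu',\qquad \|u\|,\|u'\|\le\eta.
\end{equation}
For two solutions $(u,u')$ and $(u_1,u_1')$, the element $u_1u^{-1}$ moves both ends of $[o,po]$ by at most $2\eta$. For small $\eta$ it fixes this arc, by Lemma \ref{tree}(b). So there are finitely many solutions, and they all have the same pair of norms. We can therefore choose a positive rational $\eta(p,q)<\|p\|/10$ for which the solutions of (\ref{near}) form a finite, possibly empty, subset $R(p,q)$ of $V\times V$.

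Introduce variables $\hat p_x$, $x\in I$. For a piece $p=p_{xz}$ of $I$ write $\hat p=\hat p_x^{-1}\hat p_z$, and for a piece $q$ of $\mathcal S'$ write $\hat q=q$. Let $\Pi$ be the following set of conditions.
\begin{enumerate}
\item[(1)] $\hat p_o=1$, and $\|\hat p\|=\|p\|$ for each piece $p$ of $I$.
\item[(2)] $\hat p=p$ for each piece $p$ of $I$ that lies in $A$.
\item[(3)] $\hat p=v\hat qv'$ for $p,q$ as above and $(v,v')\in R(p,q)$.
\item[(4)] For $p,q$ as above, every solution of $\hat p=u\hat qu'$ with $|u|,|u'|\le\eta(p,q)\ell$ belongs to $R(p,q)$.
\end{enumerate}
Each equality of norms is a countable set of inequalities. So $\Pi$ is a set of $2^{\aleph_0}$ first-order formulas with parameters. Let $\hat y$ be the variable at the end $y_0o$ of $I$.

\medskip\noindent{\bf Step 2: $\Pi$ implies $\psi(\bar a,\hat y)$.}
By (1), a realization of $\Pi$ is a marking of an arc $\hat I$ isometric to $I$. We claim that $\mathcal S'\cup\{I\}$ and $\mathcal S'\cup\{\hat I\}$ have exactly the same overlap relations.

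Take two pieces of $I$. If both arcs are periodic, both pieces lie in $A$ and are unchanged by (2). Otherwise the claim for this pair follows from (3) and (4).

Now take a piece $p$ of $I$ and a piece $q$ of $\mathcal S'$. If $p\in A$, use (2). If $p\notin A$, then $p$ has no relation with $q$, and we must show that $\hat p$ has none. If $q$ comes from $\mathcal G$ or from an added arc, this is (4). If $q$ comes from a minimal arc, a relation would make the arc of $\hat p$ minimal. Its bands are overlap relations between pieces of $\hat I$, and we have just seen that these hold for $I$. So the arc of $p$ would be minimal, contrary to $p\notin A$. This proves the claim.

By Lemma \ref{pres} there is an isomorphism $B(\mathcal S'\cup\{I\})\to B(\mathcal S'\cup\{\hat I\})$ that fixes $A$ and sends $y_0$ to $\hat y$. Both groups belong to $\mathfrak A$, so $G^*\models\psi(\bar a,\hat y)$. By saturation, some finite subset $\Pi_0\subset\Pi$ already implies $\psi(\bar a,\hat y)$. We may assume that $\Pi_0$ contains conditions (3) for every pair $p,q$ for which it contains (4).

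\medskip\noindent{\bf Step 3: a solution of (2) and (3) in $A$.}
Choose $\mathcal S_0\subset\mathcal S'$ consisting of all minimal arcs and finitely many others. We take it so large that it contains the arcs of $\mathcal S'$ used in $\Pi_0$, and that $A_0=B(\mathcal S_0)$ contains the pieces occurring in conditions (2) of $\Pi_0$.

The conditions (3) of $\Pi_0$ between pieces of $I$ define a system on $I$. Subdivide $I$ by Lemma \ref{im}(b), using all points mentioned in $\Pi_0$, into parts of length at most $1$. Call a part \emph{old} if its piece lies in $A_0$, and \emph{new} otherwise. The new parts are non-periodic edges, and bands map new parts to new parts. On old parts put $\hat p_{xz}=p_{xz}$.

In each orbit of new edges choose an edge $f$ and a marking $\tilde p_x$ of it, of some type $C$. Choose an arc $\gamma_f\in\mathcal G$ with a marking of type $C$, no translate of which overlaps a member of $\mathcal S_0$. Use different arcs $\gamma_f$ for different orbits. This is possible by Lemma \ref{gen}, because any one arc overlaps translates of only countably many members of $\mathcal G$. Identify $f$ isometrically with a subarc $f'\subset\gamma_f$, and denote the marking of $f'$ by $q_x$, $x\in f$.

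Let $g\in W$ be the element given by a composition of bands defined on $f$. For $x\in f$ define $v_x\in V$ by $g\tilde p_x=p_{gx}v_x$. Then $p_{gx,gz}=v_x\tilde p_{xz}v_z^{-1}$, and we put
\[ \hat p_{gx,gz}=v_x\,q_{xz}\,v_z^{-1}.\]
Another composition taking $f$ to $gf$ differs from $g$ by an element of $\Fix(f)$. This multiplies all $v_x$ on the right by one element of $C$, which commutes with $q_{xz}$. So the definition does not depend on $g$. Multiplying along $I$ and starting from $\hat p_o=1$, we obtain all the elements $\hat p_x$. They lie in the subgroup $\hat A\le A$ generated by $A_0$ and the pieces of the arcs $f'$.

The conditions (2) of $\Pi_0$ hold, because their arcs consist of old parts. The same is true of the conditions (3) in which $q$ is a piece of $\mathcal S'$. Any other condition (3) corresponds to a band, given by some $h\in W$. Put $u_t=p_{ht}^{-1}hp_t\in V$ for $t$ in its domain. For each part $[t,t']$ of the domain, old or new, our definitions give
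\[ \hat p_{ht,ht'}=u_t\,\hat p_{tt'}\,u_{t'}^{-1}.\]
The product of these equalities is the required condition.

\medskip\noindent{\bf Step 4: conditions (1) and (4).}
The only overlap relations that involve a piece $q_{xz}$ of $f'$ say that it commutes with $C$. So by Lemma \ref{pres} there is a homomorphism $r:\hat A\to W$ that is the identity on $A_0$ and sends $q_{xz}$ to $\tilde p_{xz}$. Writing elements without backtracking shows that $r$ does not increase norms. For each piece $p$ of $I$ we have $r(\hat p)=p$, and $\|\hat p\|\le\|p\|$ by construction. This proves (1). It also shows that the map $\hat Ao\to T$ induced by $r$ is isometric on $[o,\hat po]$.

Suppose that $\hat p=u\hat qu'$, as in a condition (4) of $\Pi_0$. The arcs $[o,\hat po]$ and $u[o,\hat qo]$ overlap, so $u,u'\in\hat A$. Applying $r$, we get $(r(u),r(u'))=(v,v')\in R(p,q)$. By (3), $\hat p=v\hat qv'$.

Thus $g=uv^{-1}$ lies in the kernel of $r$ and moves both ends of $[o,\hat po]$ by at most $\eta(p,q)$. It takes the midpoint of this arc to a point of the arc with the same image under $r$. Hence it fixes the midpoint. The stabilizer of this point is conjugate to $V$ in $\hat A$, so $r$ is injective on it. Therefore $g=1$ and $(u,u')=(v,v')$.

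We have realized $\Pi_0$ in $A$, and the proposition is proved.
\end{proof}

\section{Shortening automorphisms}\label{sec:short}

In this section we will prove the following result.

\begin{prop}\label{short}
For every $y\in U$ and $\varepsilon>0$ there is an automorphism $\alpha$ of $U$ that fixes $V$ pointwise and satisfies $\|\alpha(y)\|<\varepsilon$.
\end{prop}

Call two minimal arcs equivalent if they have overlapping translates. By Lemma \ref{im}(a) this is an equivalence relation, and equivalent arcs generate the same group. Choose one arc from each class, periodic if possible. By Lemma \ref{pres}, $U$ is the amalgamated product over $V$ of the groups $B(J)$, where $J$ runs over the chosen arcs and the members of $\mathcal G$. So it is enough to show that every finite subset of each $B(J)$ can be made arbitrarily short by an automorphism of $B(J)$ fixing $V$.

\subsection{Periodic and generic arcs}

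Let $J$ be periodic. We may assume that its line passes through $o$, and we mark the line by the elements $s(t)$. Lemmas \ref{tree}(a) and \ref{pres} show that $B(J)$ is presented over $V$ by the relations $s(t)s(t')=s(t+t')$ and $vs(t)v^{-1}=s(\pm t)$, $v\in E\cap V$. Hence $s(t)\mapsto s(\lambda t)$ defines an automorphism for every $\lambda>0$. Take $\lambda$ small.

Let $J\in\mathcal G$, with a marking of type $C$ such that $p_o=1$. Then $B(J)$ is obtained from $V$ by adding the letters $p_x$, $x\ne o$, subject only to $[p_x,C]=1$. Every permutation of these letters is an automorphism, and they include infinitely many letters of arbitrarily small norm.

\subsection{Finite presentations for minimal arcs}

It remains to consider a minimal arc $J$ without periodic subarcs. By Lemma \ref{tree}(b) we can pass to a subarc and assume that all subarcs of $J$ have the same finite pointwise stabilizer $C$. We also assume that $J$ starts at $o$ and that $p_o=1$. Let $\nu$ be the initial germ of $J$, and let $\mathcal X$ be a system on $J$ with dense orbits.

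Let $L$ be generated by all $g\in W$ such that $gJ$ overlaps $J$. It normalizes $C$. The set $Y=LJ$ is a subtree, on which $L/C$ acts with trivial arc stabilizers.

\begin{lemma}\label{fg}
The group $L$ is finitely generated.
\end{lemma}

\begin{proof}
Let $g_1\nu,\ldots,g_r\nu$, with $g_i\in W$, be germs of $J$ in different $\mathcal X$-orbits. Choose an isolated initial segment $w$ of $J$ so short that all the $g_iw$ lie in $J$. The orbit of $g_i\nu$ is infinite, while $J$ contains only finitely many translates of $w$. So, moving $g_iw$ by bands, we reach a translate whose initial germ lies in the domain of a band but which is not contained in that domain. It contains an end of the domain. The $r$ oriented translates so obtained are distinct. Hence $r\le 2M|\mathcal X|$.

Take $r$ maximal, and let $gJ$ overlap $J$. By density, some composition $h$ of bands takes $\nu$ into $J\cap g^{-1}J$. Then $gh\nu=h'g_i\nu$ for some $i$ and some composition $h'$. So $g\in h'g_iCh^{-1}$, and $L$ is generated by $C$, the $g_i$ and the elements defining $\mathcal X$.
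\end{proof}

We will use the following form of the Rips--Sela structure theorem.

\begin{prop}[{\cite[Theorem 5.1]{Gui}}]\label{rips}
Let a finitely generated group act minimally and non-trivially on an $\R$-tree, with trivial arc stabilizers. Suppose that it has no free splitting relative to a given finite family of elliptic subgroups. Then the tree is a graph of actions in which each vertex action is simplicial, or is an action on a line with dense orbits, or is dual to an arational measured foliation on a compact $2$-orbifold.
\end{prop}

\begin{lemma}\label{fp}
Only finitely many $L$-orbits of points $x\in Y$ have stabilizer $L_x\ne C$. These stabilizers are finitely generated, and $L$ is finitely presented relative to them.
\end{lemma}

\begin{proof}
Consider Grushko decompositions of $L/C$ relative to finite families of finitely generated elliptic subgroups. They become coarser as the family grows, so they stabilize. For a stable decomposition, each non-trivial point stabilizer lies in a conjugate of a unique relatively indecomposable factor. It is enough to prove the assertions for each such factor. If the factor is elliptic, it is itself a point stabilizer.

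Otherwise apply Proposition \ref{rips} to its minimal subtree. A simplicial edge would give a relative free splitting. A line with dense orbits would admit arbitrarily small translations, whereas every arc of $Y$ has an isolated subarc by Lemma \ref{tree}(c). So all non-degenerate vertex actions come from orbifolds. Their groups are finitely presented and have finitely many conjugacy classes of point stabilizers, all finitely generated.

Thus the factor is the fundamental group of a finite graph of groups with finitely generated edge groups, whose vertex groups are orbifold groups and point stabilizers. Since the factor is finitely generated, so are the vertex groups. The assertions follow.
\end{proof}

Choose a set $R\subset J$ of representatives of the $L$-orbits in $Y$, with $o\in R$. Then
\begin{equation}\label{BS}
B(J)=\big\langle\, V,\ L,\ p_x\ (x\in R)\ \big|\ p_o=1,\ \ p_x^{-1}hp_x=\iota_x(h)\ \ (x\in R,\ h\in L_x)\,\big\rangle,
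\end{equation}
where $\iota_x:L_x\to V$ is conjugation by $p_x$ in $W$. Indeed, write each $p_z$, $z\in J$, as an element of $Lp_xV$ with $x\in R$. The displayed relations then determine the element $p_{gz}^{-1}gp_z\in V$ whenever $g\in L$ and $z,gz\in J$. Each overlap relation follows from two such equalities, one at each end of the overlap. These equalities also express the generators of $L$ in terms of $V$ and the $p_z$. So (\ref{BS}) follows from Lemma \ref{pres}.

Enlarge $\mathcal X$ so that its elements and $C$ generate $L$. Let $\Sigma\subset J$ be a finite set that contains the ends of $J$ and of the domains of the bands, and meets every orbit with $L_x\ne C$. Put
\[ H=\langle V,\ p_x\ (x\in\Sigma)\rangle .\]
We take $\Sigma$ so large that $H$ contains the finite set to be shortened.

By (\ref{BS}), $B(J)$ is a multiple HNN extension of $H$ whose associated subgroups lie in $V$. So every automorphism of $H$ fixing $V$ extends to $B(J)$. The group $H$ is presented by the part of (\ref{BS}) that involves the orbits meeting $\Sigma$. The relations of each $L_x$ follow there from those of $V$. Hence, by Lemma \ref{fp}, $H$ is finitely presented over $V$.

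\subsection{Presentations with short generators}

We will cut a presentation of $H$ along a track, in the manner of Dunwoody \cite{Dun} and Delzant \cite{Del}. As in Makanin's process, a repetition among the resulting presentations will give an automorphism.

Take a finite presentation of $H$ over $V$ on the generators $p_x$, $x\in\Sigma$, that includes the overlap relations of $\mathcal X$. Add generators $p_{xe}$ and relations $p_xp_{xe}=p_e$, where $e$ is the far end of $J$. Introduce generators for the prefixes of the relators, so that all relators become \emph{triangles}: words of length three in generators, their inverses, and constants from $V$. Generators that lie in $V$ are treated as constants.

Let $D$ be the disjoint union of the arcs $[o,so]$ over the generators $s$. We identify $J$ with the arc of $p_e$. Each triangle maps onto a possibly degenerate tripod in $T$, and each non-degenerate leg gives a band on $D$, defined by an element of $H$. The triangles defining the added generators show that each germ of $D$ is equivalent to a germ of $J$. The triangulated overlap relations show that $\mathcal X$-equivalent germs of $J$ remain equivalent. So all orbits of germs of this system are dense in $D$.

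\begin{lemma}\label{cut}
There is a finite list of finite presentations over $V$ such that, for every $\varepsilon>0$, the group $H$ has one of these presentations on generators of norm less than $\varepsilon$.
\end{lemma}

\begin{proof}
Let $w$ be an isolated initial segment of $J$. A \emph{window} is an oriented subarc of $D$ obtained from $w$ by a composition of bands defined on all of $w$. There are finitely many windows. Their initial germs are called \emph{marks}. For each mark $\mu$ choose $h_\mu\in H$ taking $w$ to its window, with $h_\nu=1$. Any finite part of the orbit of $\nu$ consists of marks when $w$ is short enough. So we can make the gaps between marks, and between marks and ends, smaller than $\varepsilon$.

The germs of an arc are linearly ordered; at an interior point, the backward germ precedes the forward one. If $\mu_1<\dots<\mu_k$ are the marks on $[o,so]$, write $s$ as the product of the \emph{letters}
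\[ h_{\mu_1},\quad h_{\mu_1}^{-1}h_{\mu_2},\quad\ldots,\quad h_{\mu_k}^{-1}s .\]
They have norm less than $\varepsilon$. We regard them as distinct formal generators.

Consider a triangle. If a window on one side lies in a leg, the band of that leg takes it to a window on another side. Join the two marks by a chord. When the sides are placed in the tripod, the elements chosen for the two windows differ by an element of $\Fix(w)=C$, and we label the chord by it.

The chords do not cross, and they cut the triangle into polygons. The window of a mark without a chord contains the centre of the tripod, so there are at most $3M$ such marks. Call a polygon \emph{exceptional} if it is central, contains a corner, or contains a mark without a chord. The number of exceptional polygons and their numbers of sides are bounded independently of $w$. Every other polygon is a rectangle with two chords and two letters.

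Let $H'$ be the group over $V$ generated by the letters, with the following relations: the boundary words of all polygons, and the relation that the first letter of $J$ is trivial. These relations hold in $H$ and imply the triangles. So there are homomorphisms $H\to H'\to H$ whose composition is the identity.

The first homomorphism is onto. To see this, consider the product of the letters that precede a mark on its arc. For $\nu$ this product is trivial. If it lies in the image of $H$ for one end of a chord, then it does so for the other end, by the polygons between the chord and the corner of its leg. Every mark is connected to $\nu$ by chords. So all these products, and hence all letters, lie in the image. Thus $H'=H$.

The rectangles give relations $t=c\,t'^{\pm1}c'$ with $c,c'\in C$. They generate an equivalence relation on letters. Each class contains a letter that occurs on an exceptional polygon. Otherwise the marks bounding the letters of the class would form a finite set of germs invariant under all bands, contrary to density. Therefore the number of classes is bounded.

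Use rectangles to eliminate all letters but one from each class. The remaining rectangles become relations $t=c\,t^{\pm1}c'$, for which there are boundedly many possibilities. The other relations are bounded in number and length. All constants come from $C$ or from the original triangles. So only finitely many presentations occur.
\end{proof}

By Lemma \ref{cut}, there are generating tuples $\bar t_1,\bar t_2,\ldots$ of $H$ over $V$ that have the same presentation and whose norms tend to $0$. The map $\bar t_1\mapsto\bar t_j$ defines an automorphism $\alpha_j$ of $H$ fixing $V$. Each $y\in H$ is a fixed word in $V$ and $\bar t_1$, so $\|\alpha_j(y)\|\to0$. Proposition \ref{short} is proved.

\section{Decision algorithm}\label{sec:alg}

\subsection{Effectiveness of the bound on witnesses}

We now prove Theorem \ref{bound}. It is enough to show that for every $\phi$ the theory $\mathcal T$ proves (\ref{wit}) for some $N$. The algorithm then enumerates the consequences of $\mathcal T$ until it finds such a sentence, and this sentence is true in $G$.

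We argue by induction on the number of quantifiers of $\phi$. Suppose that $\mathcal T$ proves (\ref{wit}) for no $N$. By compactness there are a $(2^{\aleph_0})^+$-saturated model $G^*$ of $\mathcal T$ and a tuple $\bar a$ such that $\phi(\bar a,y)$ has a solution, but none of length at most $N(1+\sum|a_i|)$ for any standard $N$. By the least number principle there is a solution $y_0$ of minimal length $\ell$. Form $W$, $V$ and $U$ with this $\ell$. Then $\bar a$ lies in $V$ and $y_0\in W$.

We claim that all subformulas of $\phi$, including $\phi$, are absolute for all $A\in\mathfrak A$. This is clear for atomic formulas and passes to boolean combinations. Let $\exists z\,\psi$ be a subformula, with $\psi$ absolute, and suppose that it holds in $G^*$ at a tuple from $A$. By the induction hypothesis, $G^*$ satisfies a bound (\ref{wit}) for $\psi$. So there is a witness in $W$, and Proposition \ref{app} gives one in $A$. This proves the claim.

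Now apply Proposition \ref{app} to $\phi$ and $U$. We get $y\in U$ with $U\models\phi(\bar a,y)$. By Proposition \ref{short}, some automorphism $\alpha$ of $U$ fixes $\bar a$ and satisfies $\|\alpha(y)\|<1$. Then $\phi(\bar a,\alpha(y))$ holds in $U$, and hence in $G^*$. But $|\alpha(y)|<\ell$, a contradiction. Theorem \ref{bound} is proved.

\subsection{Reduction to the peripheral subgroups}\label{sec:red}

Let $G$ be as in Theorem \ref{main}, with the metric of Lemma \ref{adm}. The groups $P_i$ are finitely generated \cite{O06}. Let $\mathcal P$ be the many-sorted structure consisting of these groups, with constants for their generators and no relations between different sorts. A \emph{pattern} is a word whose letters are elements of $S^{\pm1}$, or variables of the sorts $P_i$ and their inverses.

\begin{lemma}\label{pat}
There is an algorithm that, given a pattern $w$, finds a formula over $\mathcal P$ expressing that $w=1$ in $G$.
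\end{lemma}

\begin{proof}
We first show that such a formula exists, by induction on the length of $w$. Trivial letters can be deleted. A solution of $w=1$ labels a cycle in the relative Cayley graph. Suppose that two of its edges have labels $x,x'\in P_i$ and lie in the same coset of $P_i$. Then, cyclically, $w=xux'u'$, and there are $a,a'\in P_i$ with
\[ ua^{-1}=1,\qquad u'a'^{-1}=1,\qquad xax'a'=1.\]
Conversely, these equations imply $w=1$. The first two are shorter patterns, and the third is an equation in $P_i$. If there are no two such edges, then all peripheral edges of the cycle are isolated components. Their labels then lie in a finite set depending only on the length of the cycle, by \cite[Lemma 2.27]{O06} and the linear relative isoperimetric inequality. These finitely many solutions can be listed using constants.

Since the graph is hyperbolic, there is $r$ such that every cycle of length greater than $2r$ has a non-geodesic subpath of length at most $r$. Up to renaming variables there are finitely many patterns of length at most $2r$. We build their formulas into the algorithm. A longer word $w$ is trivial if and only if some cyclic permutation of it has the form $uw'$, with $u$ of length at most $r$, and there is a shorter word $u'$ with $uu'^{-1}=1$ and $u'w'=1$. There are finitely many patterns for $u'$, and we quantify existentially over their variables. This computes the formula recursively.
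\end{proof}

Take a sentence about $G$, or a formula with free variables in the $P_i$, and put it in prenex form. Regard the constants as further free variables. All free variables then have length at most $1$. Apply Theorem \ref{bound} to the quantifiers from the outermost to the innermost, writing $\forall$ as $\neg\exists\neg$. At each step the earlier variables range over known balls, so we can compute a ball to which the next quantifier may be restricted.

A quantifier over a ball is a finite disjunction or conjunction, over patterns, of quantifiers over the $P_i$. After this substitution, Lemma \ref{pat} translates the atomic formulas. We obtain an equivalent formula over $\mathcal P$.

Each atomic formula over $\mathcal P$ involves only one sort. Working from the innermost quantifier outwards, we pass to disjunctive normal form and move the conjuncts of other sorts out of the scope of each existential quantifier. The result is a boolean combination of formulas, each about one $P_i$. This proves Theorem \ref{main}.

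\subsection{Virtually polycyclic peripheral subgroups}

A finitely generated virtually abelian group is interpretable in $(\mathbb Z,+,1)$, so its theory is decidable. By Theorem \ref{main}, the theory of $G$ is decidable if all the $P_i$ are virtually abelian.

Suppose that $P=P_i$ is virtually polycyclic and not virtually abelian. It has a normal abelian subgroup containing an element $a$ of infinite order. For $g\notin P$ the intersection $P\cap gPg^{-1}$ is finite \cite{O06}. Hence the centralizer of $a$ lies in $P$, and
\[ P=\{g\in G:\ [a,gag^{-1}]=1\}.\]
So $P$ is definable in $G$. A finitely generated virtually solvable group that is not virtually abelian has undecidable elementary theory \cite{Nos}. Therefore the theory of $G$ is undecidable. This proves Theorem \ref{poly}.

\end{document}
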